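\documentclass[leqno,a4paper,11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\An}{\mathbb A}
\newcommand{\dd}{\mathfrak d}
\newcommand{\db}{\bar\partial}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\lp}{\preceq}
\newcommand{\osc}{\operatorname{osc}}

\title{Noise prevents the collapse of skyrmion clusters\\ in the stochastic Landau-Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the stochastic Landau-Lifshitz-Gilbert equation on the two-dimensional torus, with arbitrary damping and a smooth non-degenerate noise. We prove that almost surely no cluster of equally oriented bubbles collapses, whatever their number, degrees and relative scales. In particular, a solution of any degree $N$ stays smooth as long as its energy stays below $4\pi|N|+8\pi$.
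\end{abstract}
{\small\textit{Mathematics Subject Classification---} Primary 60H15, 35B44, 35K55; Secondary 58E20, 82D40}

\section{Introduction}

The magnetization of a ferromagnetic film is a map $m$ with values in the sphere $\mathbb S^2$. If exchange is the only contribution to the effective field, and thermal agitation is modelled by a Gaussian field, it obeys
\begin{equation}\label{SLL}
dm=\big(-\alpha\, m\times(m\times\Delta m)+m\times\Delta m\big)dt+m\times\circ\,(G\,dW),\qquad m(0)=m_0 .
\end{equation}
Here $\alpha>0$ is the damping and $GW=\sum_iG_i(x)W^i(t)$, with independent Brownian motions $W^i$. We pose \eqref{SLL} on the torus $\mathbb T^2$. The energy $E=\frac12\int|\nabla m|^2$ splits as
\[
E=E_++E_-,\qquad E_\pm=\frac14\int|\partial_1m\mp m\times\partial_2m|^2,\qquad E_+-E_-=4\pi\deg m .
\]
A skyrmion (a holomorphic bubble) carries only $E_+$, and an antiskyrmion carries only $E_-$.

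Weak martingale solutions of \eqref{SLL} were constructed in \cite{BGJ}. Alouges, de Bouard and Hocquet \cite{ADH} obtained them as subsequential limits of a linearly implicit scheme. The obstacle to a stronger theory is the possible formation of singularities. In dimension two, Goldys, Jiao and Melcher \cite{GJM} showed that the solution is strong until a quantum $4\pi$ of energy concentrates at a point. Without noise this does happen: Wei, Zhang and Zhou \cite{WZZ} construct, in the plane, skyrmions which collapse in finite time.

Whether collapse survives the noise has been explored numerically in \cite{BBP}. Hocquet \cite{Ho} proved that it does for the harmonic map flow, if the noise preserves corotational symmetry. On the other hand, the formal analysis of van den Berg and Williams \cite{BW} indicates that a shrinking bubble generically turns around and grows again. One therefore expects a non-degenerate noise to prevent collapse. To our knowledge the literature contains no result of this kind. For small $E_-$, deterministic singularities were studied by Song and Waldron \cite{SW} and by He, Li and Song \cite{HLS}; the latter paper also reports an extension of \cite{SW} to the Landau-Lifshitz flow, due to Li and Song. These works bound the scale of concentration and the regularity of the limit map. They do not address instability.

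We prove here that the noise rules out every singularity whose bubbles all have the same orientation. No symmetry, rate or profile is assumed, and the energy is arbitrary. Singularities at which a skyrmion and an antiskyrmion concentrate together are not excluded (see Remark \ref{rem_limit}).

Several ideas are borrowed. The reduction to a random equation comes from \cite{GLT,GJM}, and the use of $E_-$ as a coercive quantity from \cite{To,SW}. The functional of Section \ref{sec_mom} is a localized form of the angular momentum of \cite{PT}. The equation of Section \ref{sec_red} is a stochastic version of the nonlocal law which appears in \cite{BHK,DPW,WZZ}. There it serves to build particular solutions, whereas we derive it for a given one. The last step is in the spirit of the results on non-convergence to unstable points \cite{Pe}.

\paragraph{Notation.}
We write $x=x_1+ix_2=\vr e^{i\theta}$, $\partial=\frac12(\partial_1-i\partial_2)$, and $\gamma=\alpha+i$. On vectors tangent to $\mathbb S^2$ at $u$, the number $i$ acts as $u\times$. On such vector fields $\nabla$ is the covariant derivative, $D=\frac12(\nabla_1-i\nabla_2)$ and $\bar D=\frac12(\nabla_1+i\nabla_2)$. Discs are denoted by $B_\vr(y)$, and $\An_\vr=B_{2\vr}\setminus B_\vr$, $Q_r=[-r^2,0)\times B_r$. The cut-off $\chi$ is radial, equal to $1$ on $B_1$ and supported in $B_2$, and $\chi_\vr=\chi(\cdot/\vr)$. The mean of $f$ on circles centred at $0$ is $f^\circ$, and $f^\perp=f-f^\circ$. We set
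\[
\|f\|_O=\|f\|_{L^2(O)},\qquad \av{f}_O^2=r^{-2}\int_{-r^2}^0\|f(t)\|_O^2\,dt,\qquad \osc(O)^2=\fint_O\Big|u-\fint_Ou\Big|^2 .
\]
The parameter $r$ is small, and $o(\cdot)$ refers to $r\to0$. We write $f\ls g$ for $f\le Cg$, and
\[
f\lp g\quad\text{if, for every }\kappa>0,\quad f\le C_\kappa r^{-\kappa}g .
\]
The letter $c$ denotes small positive constants. Constants may depend on the solution.

\section{Main result}

We assume that $m_0$ is smooth and that
\begin{equation}\label{H}
\sum_i\|G_i\|_{H^k}^2<\infty\ \text{ for all }k,\qquad \operatorname{span}\{\nabla G_i(x)\}_i=\mathbb R^{2\times3}\ \text{ for all }x .
\end{equation}
Twelve Brownian motions are enough: multiply the three basis vectors by $\cos x_k$ and $\sin x_k$.

Let $\mathcal R(t,x)\in SO(3)$ solve $d\mathcal R\,\xi=\mathcal R\xi\times\circ\,GdW$ for all $\xi$, with $\mathcal R(0)=\mathrm{Id}$. Define $A_k$ by $A_k\times=\mathcal R^{-1}\partial_k\mathcal R$. Then $dA_k=-\mathcal R^{-1}\circ d\,\partial_k(GW)$, and almost surely $A\in C_t^{1/2-\kappa}C_x^k$ for all $\kappa,k$. The map $U=\mathcal R^{-1}m$ solves
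\begin{equation}\label{U}
\partial_tU=\gamma\,\Pi_{U^\perp}\sum_k(\partial_k+A_k\times)^2U .
\end{equation}
We use the following facts from Struwe's theory \cite{St,Ha}, which is carried over to \eqref{U} in \cite{GJM}. There is a unique solution, smooth in $x$, on a maximal interval $[0,T)$, and $U(t)$ depends only on $A|_{[0,t]}$. If $T<\infty$, then $\nabla U\in L^\infty_tL^2_x$ and $\partial_tU\in L^2_{t,x}$ on $[0,T)$. There is $\ve_0>0$ such that
\begin{equation}\label{eps}
\sup_{[t-\vr^2,t]}\|\nabla U\|_{B_\vr(y)}\le\ve_0\quad\Longrightarrow\quad|\nabla^kU(t,y)|\le C_k\vr^{-k}\ \text{ for all }k .
\end{equation}
Finally, if $T<\infty$, the set of \emph{singular points}, where energy concentrates as $t\uparrow T$, is finite and not empty.

\begin{lemma}\label{lem_quant}
At a singular point $x_0$, the densities of $E_\pm(m(t))$ concentrate masses $4\pi k_\pm$ as $t\uparrow T$, where $k_\pm$ are non-negative integers.
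\end{lemma}

\begin{definition}
The singular point is pure if $k_+=0$ or $k_-=0$.
\end{definition}

\begin{theorem}[No pure collapse]\label{thm}
Let $\alpha>0$, let $m_0$ be smooth, and assume \eqref{H}. Almost surely, the solution of \eqref{SLL} has no pure singular point. That is, on $\{T<\infty\}$, every singular point has $k_+\ge1$ and $k_-\ge1$.
\end{theorem}

\begin{corollary}\label{cor}
Almost surely on $\{T<\infty\}$, $\lim_{t\uparrow T}E(m(t))\ge4\pi|\deg m_0|+8\pi$. If $E(m_0)$ is below this level and $G$ is replaced by $\ve G$, then there is $c>0$ such that
\[
\mathbb P(T\le c\,\ve^{-2})\le\exp(-c\,\ve^{-2})\qquad\text{for all }\ve>0 .
\]
\end{corollary}

\begin{remark}\label{rem_limit}
The corollary holds whether or not the solution with $\ve=0$ blows up. The theorem falls short of global regularity. The noise may raise the energy enough to create a skyrmion--antiskyrmion pair, and our estimates need one of $E_\pm$ to be locally small.
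\end{remark}

We need one pathwise property of the noise. Like Lemma \ref{lem_quant}, it is proved in Section \ref{sec_end}.

\begin{lemma}\label{lem_noise}
Set $n(r)=r+r^{2/3}[A(\cdot,x_0)]_{C^{1/3}([T-r^2,T])}$. Almost surely, for every $(T,x_0)$, one has $n(r)\lp r$, and the sequence $2^jn(2^{-j})$ has bounded Ces\`aro means.
\end{lemma}

The proof of Theorem \ref{thm} is organized as follows. Sections \ref{sec_en} to \ref{sec_red} are deterministic and describe an arbitrary pure singularity. A bubble $z/x$ moves in the plane of the parameter $z$ with a velocity proportional to the surrounding value of $\db U$, and it collapses when $z$ hits $0$. During the last time interval of length $\tau$, the noise displaces $z\log|z|$ by an amount of order $\tau^{3/2}$. We must show that the rest of the cluster cannot compensate for this displacement.

Section \ref{sec_en} contains the energy estimates. In Section \ref{sec_two} we show that the surrounding field is either of the size of the noise, or much larger and almost constant. In the first case it is enough to follow one bubble inside the cluster (Section \ref{sec_track}). The second case requires more precision. We show that the cluster is then a bubble of degree one, with all other bubbles near its centre (Section \ref{sec_mom}), and we identify the equation for $z$ up to $O(\tau^{3/2+c})$ (Section \ref{sec_red}). In Section \ref{sec_end} we deduce that collapse imposes a constraint on the noise at most scales, and that this has probability zero.

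\section{Energy estimates}\label{sec_en}

Fix a path satisfying Lemma \ref{lem_noise}, and a pure singular point $(T,x_0)$. After a reflection of $\mathbb T^2$ we may assume $k_-=0$. Put $b=A(T,x_0)$, $b\cdot x=x_1b_1+x_2b_2$, and
\[
u(t,x)=\exp\big((b\cdot x)\times\big)U(T+t,x_0+x),\qquad a(t)=A(T+t,x_0)-b .
\]
Then $u$ solves \eqref{U} with a connection equal to $a(t)$ at $x=0$, and $|a|\le n(r)$ on $[-r^2,0]$. For $p\in\mathbb R^{2\times3}$ let
\[
\psi=\tfrac12(\partial_1u+i\partial_2u),\qquad\Xi_p=\tfrac12(p_1\times u+i\,p_2\times u),\qquad\psi_p=\psi+\Xi_p .
\]
The tension field of $u$ is $4D\psi$. One has $\nabla\Xi_p=\frac i2\big((p_1+ip_2)\cdot u\big)\nabla u$, so the tangential part of $2\sum a_k\times\partial_ku$ is $4D\Xi_a+O(|a||\psi|)$. Hence
\begin{equation}\label{eq}
u_t=\gamma(4D\psi+F),\qquad F=4D\Xi_a+F' .
\end{equation}
Here $F'$ is the sum of a bounded function of $(t,x,u)$, Lipschitz in $(x,u)$, and of a term $O(|a||\psi|+|x||\nabla u|)$. We set
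\[
\dd_p^2=|\nabla\psi_p|^2+|\nabla u|^2|\psi_p|^2+|u_t|^2,\qquad\dd=\dd_0,\qquad X(r)=n(r)+r^{-1}\av{\psi}_{B_r}.
\]
Since $k_-=0$, the norm $\|\psi(t)\|_{B_{r_0}}$ is as small as we wish on a small cylinder $Q_{r_0}$. We work in this cylinder.

\begin{proposition}\label{pro_en}
There is $c>0$ such that, for $(t,y)\in Q_r$ and $\vr\le r$,
\begin{gather}
\|\psi(t)\|_{B_r}+r\av{\dd}_{B_r}\ls rX(2r),\label{cac}\\
\|\psi(t)\|_{B_\vr(y)}\ls(\vr/r)^c\,rX(4r).\label{mor}
\end{gather}
Moreover, whenever $\vr/r\to0$,
\begin{equation}\label{inner}
\av{\dd_a}_{B_\vr}=o(X(4r)).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal J=u\cdot\partial_1u\times\partial_2u=\frac12|\nabla u|^2-2|\psi|^2$. Since $[\nabla_1,\nabla_2]=-i\mathcal J$, every compactly supported tangent field $\xi$ satisfies
\begin{equation}\label{wei}
4\int|D\xi|^2=\int|\nabla\xi|^2+\tfrac12|\nabla u|^2|\xi|^2-2|\psi|^2|\xi|^2 .
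\end{equation}
For constant $p$ we have $\nabla_t\psi_p=\bar Du_t+O(|p||u_t|)$. Multiply by $\eta^2\psi_p$, where $\eta$ is a cut-off, integrate by parts, and use \eqref{eq} and \eqref{wei}. The quartic term is absorbed by Ladyzhenskaya's inequality, because $\psi$ is small in $L^2$. We obtain
\begin{multline}\label{enin}
\frac d{dt}\int\eta^2|\psi_p|^2+c\int\eta^2\dd_p^2\ls\int(|\nabla\eta|^2+|\eta\eta_t|)|\psi_p|^2\\
+\int\eta^2\big((|a-p|+|x|)^2|\nabla u|^2+|p|^2|\psi|^2+1\big).
\end{multline}
Taking $p=0$ gives \eqref{cac}.

Let $e(\vr)=\sup\|\psi\|^2_{B_\vr(y)}+\iint|\nabla\psi|^2$, computed on the backward cylinder of radius $\vr$ at $(t,y)$. On this cylinder $\|\psi\|_{L^4}^2\ls e(\vr)$. By \eqref{enin} and H\"older's inequality, $e(2^{-k}\vr)\ls\|\psi\|^2_{L^4(O_k)}+4^{-k}\vr^2n(2r)^2$, where $O_k$ is the shell between the cylinders of radii $2^{-k}\vr$ and $2^{1-k}\vr$. The shells are disjoint. Summing over $k\le K$ gives $e(2^{-K}\vr)\ls K^{-1/2}e(\vr)+\vr^2n(2r)^2$. We fix $K$ large and iterate, which proves \eqref{mor}.

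For \eqref{inner}, cut $[-r^2,0)$ into intervals of length $\delta r^2$. On each, let $p$ be the initial value of $a$, so that $|a-p|\le\delta^{1/3}n(r)$. Take $\eta$ supported in $B_{\delta'r}$, equal to $1$ on $B_{\delta''r}$, with $|\nabla\eta|\le\delta/(|x|\log(r/|x|))$. This is possible if $\delta''$ is small enough. We sum \eqref{enin} over the intervals. The initial terms are bounded by \eqref{mor}, and the term with $\nabla\eta$ by the logarithmic Hardy inequality and \eqref{cac}. This gives
\[
\av{\eta\dd_a}^2\ls(\delta^{-1}\delta'^{\,2c}+\delta^{2/3})X(4r)^2 .
\]
Choose $\delta$ small, and then $\delta'$.
\end{proof}

We write $N(t)=n(r)+\|\dd(t)\|_{B_r}+r^{-1}\|\psi(t)\|_{B_r}$. Its quadratic mean on $[-r^2,0)$ is $\ls X(2r)$. By the Poincar\'e and Ladyzhenskaya inequalities,
\begin{equation}\label{N}
\|\psi\|_{B_\vr}\ls\vr\log(2r/\vr)N,\qquad\|\psi\|^2_{L^4(B_r)}\ls\|\psi\|_{B_r}N .
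\end{equation}
Next, $\Delta u=-2\partial_1u\times\partial_2u+2\partial_1\psi-2\partial_2(u\times\psi)$. Comparison with a harmonic function and Wente's inequality give, for concentric discs,
\begin{equation}\label{wente}
\|\nabla u\|_{B_{\delta\vr}}\ls(\delta+\|\nabla u\|_{B_\vr})\|\nabla u\|_{B_\vr}+\|\psi\|_{B_\vr}.
\end{equation}

\begin{lemma}\label{lem_loc}
Suppose that $rX(r)\lp r^\nu$, with $0<\nu\le1$. There is $e\in\mathbb S^2$ such that, on $Q_r$,
\[
|x||u-e|+\big\||x|\nabla u\big\|_{B_r}+\|\nabla u\|_{L^1(B_r)}\lp r^{1+\nu}.
\]
Moreover $|x|^2|\nabla u|\lp r^{1+\nu}$ where $|x|\ge r^{1+\nu-\kappa}$, for any fixed $\kappa>0$.
\end{lemma}

\begin{proof}
As $t\uparrow0$, $u(t)$ converges smoothly away from $0$ to a map $u(0)\in H^1$. Iterating \eqref{wente} gives $\|\nabla u(0)\|_{B_r}\lp r^\nu$. For $\mathcal E=\|\eta\nabla u\|^2$ with $\eta$ supported in $B_r$, integration by parts gives
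\begin{equation}\label{loc}
|\mathcal E'|\ls\|\dd\|_{B_r}^2+\|\nabla\eta\|_\infty\|\dd\|_{B_r}\mathcal E^{1/2}.
\end{equation}
Integrating backward from $0$, we get $\|\nabla u(t)\|_{\An_\vr}\lp r^{1+\nu}/\vr$. The bounds on $\nabla u$ follow, the pointwise one by \eqref{eps} and interpolation. In particular $u(0)$ has a limit $e$ at $0$, and $|u(0)-e|\lp r^\nu$ on $B_r$. Since $\|u(t)-u(0)\|_{B_r}\lp r^{1+\nu}$, we have $|u-e|\lp r^\nu$ for $|x|\simeq r$. It remains to integrate $\nabla u$ inward.
\end{proof}

By \eqref{mor}, the lemma applies with some $\nu>0$. We take $e$ as north pole and use the coordinate $w=(u_1+iu_2)/(1+u_3)$, in which the metric is $4(1+|w|^2)^{-2}|dw|^2$. We write $\xi^w$ for the coordinate of a tangent vector $\xi$. Then
\[
\vp:=\psi^w=\db w,\qquad(D\xi)^w=\partial\xi^w+B\xi^w,\qquad B=-\frac{2\bar w\,\partial w}{1+|w|^2}.
\]
The function $\Xi_p^w$ is a quadratic polynomial in $w$, and we denote its constant term by $\hat p$. The map $p\mapsto\hat p$ is linear and onto $\mathbb C$. Finally, $\Sigma(t)=\{|w|>1\}$ and $v=xw$.

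\section{The two regimes}\label{sec_two}

Let $\Phi=\chi(w)w$ and $P=\chi(w)\vp$. From \eqref{eq} and $\vp_t=\db w_t$ we get
\begin{gather}
\db\Phi=P+O(1_\Sigma|\nabla u|),\qquad\Phi_t=4\gamma\partial P+F_0(t)+S+O(1_\Sigma|u_t|),\label{Phi}\\
P_t-\gamma\Delta P=\db S+\sigma,\label{P}
\end{gather}
where $F_0$ is bounded and independent of $x$, and
\[
|S|\ls|u-e||\nabla u||\psi|+(|a|+|x|)|\nabla u|+|x|+|u-e|,\qquad|\sigma|\ls1_\Sigma|\nabla u||u_t| .
\]

\begin{proposition}\label{pro_two}
One has $X\lp1$, so that Lemma \ref{lem_loc} holds with $\nu=1$. Moreover, one of the following holds.

\emph{Diffusive regime.} The sequence $2^jX(2^{-j})$ has bounded Ces\`aro means.

\emph{Ballistic regime.} There are $\mu(r)\in\mathbb C^*$ such that $\mu(kr)/\mu(r)\to1$ locally uniformly in $k>0$, and
\[
r^{-1}\av{P-\mu(r)}_{B_r}+n(r)=o(|\mu(r)|),\qquad X(r)\simeq|\mu(r)|=r^{o(1)} .
\]
\end{proposition}

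The proof uses the next lemma, which relies only on the bound $X\lp1$ and is proved afterwards.

\begin{lemma}\label{lem_perp}
One has $\av{|x|\nabla P^\perp}_{B_r}+\av{P^\perp}_{B_r}\lp r^2$, and $\|xP^\perp(t)\|_{B_r}\lp r^3$ for $t\in[-r^2,0]$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pro_two}]
\textit{Step 1: caloric approximation.} In quadratic mean on $[-r^2,0)$, Lemma \ref{lem_loc} and Proposition \ref{pro_en} give
\[
\|\sigma\|_{L^1(B_r)}=o(X(4r)),\qquad\|S\|_{B_r}\ls X(2r),\qquad\|S\|_{L^1(B_r)}\lp r^{1+\nu}X(2r).
\]
We have $\|e^{\gamma t\Delta}\|_{L^1\to L^2}\ls t^{-1/2}$ and $\|\nabla e^{\gamma t\Delta}\|_{L^{4/3}\to L^2}\ls t^{-3/4}$. By Duhamel's formula there is a solution $H$ of $H_t=\gamma\Delta H$ on $Q_r$ such that
\[
r^{-1}\av{P-H}_{B_r}+r^{-1}\av{1_\Sigma\psi}_{B_r}=o(X(4r)).
\]
For the second term we used \eqref{N}.

Let $r_j=\delta^j$, $X_j=X(r_j)$, $n_j=n(r_j)$. Let $|\cdot|_j$ be the quadratic mean on $Q_{r_j}$, and $\mu_j$ the mean of $P$ there. Put $o_j=|P^\circ-\mu_j|_j+|1_\Sigma\psi|_j$ and $s_j=|P^\perp|_j$, so that $X_j\simeq|\mu_j|+o_j+s_j+n_j$. We apply the interior estimates to $H$ and $H^\circ$, noting that $\nabla H^\circ=0$ at $x=0$. For $j$ large,
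\[
X_{j+1}\le CX_j,\qquad o_{j+1}\le C\delta^2o_j+o(X_j),\qquad|\mu_{j+1}-\mu_j|\le Co_j+o(X_j),
\]
with $C$ independent of $\delta$. Since $\delta$ is arbitrary, the first inequality gives $X\lp1$.

\textit{Step 2: the alternative.} Fix $\delta\le1/8$ with $C\delta\le1/4$, and let
\[
M_j=r_j\sum_i2^{-|i-j|}(n_i+s_i)/r_i,\qquad y_j=o_j+M_j .
\]
By Lemma \ref{lem_perp}, $M_j\lp r_j$. Also $\delta/2\le M_{j+1}/M_j\le2\delta$, and hence $y_{j+1}\le y_j/4+o(|\mu_j|+y_j)$.

Suppose that $y_j\le|\mu_j|/4C$ for arbitrarily large $j$. Then this inequality propagates, $y_j/|\mu_j|\to0$, and $\mu_{j+1}/\mu_j\to1$. This is the ballistic regime.

Otherwise $X_j\ls y_j$. Then $o_{j+1}/M_{j+1}\le(\frac12+o(1))\,o_j/M_j+o(1)$, so that $X_j\ls M_j\lp r_j$. The field $\tilde S$ in the proof of Lemma \ref{lem_perp} below is now $\lp r$ in $L^2(B_r)$ and $\lp r^{3-2\kappa}$ in $L^1(B_r)$, in quadratic mean. As in Step 1, $P^\perp$ is within $O(r_j^{5/4})$, for $|\cdot|_j$, of a caloric function with zero circular means. Such a function is linear in $x$ up to terms of parabolic order two. Campanato's iteration then gives $s_j\ls r_j$. We conclude with Lemma \ref{lem_noise} that the regime is diffusive.
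\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_perp}]
Fix a small $\kappa>0$. For small $|t|$, $\Sigma(t)\subset B_{|t|^{1-\kappa}}$. Let $\tilde P=(1-\chi_{|t|^{1-\kappa}})P^\perp$, multiplied by a radial cut-off of a fixed small cylinder. The commutators in its equation have zero circular means, and any such function $f$ equals $\operatorname{div}\big((-x_2,x_1)\partial_\theta^{-1}f\big)$. Thus
\[
\tilde P_t-\gamma\Delta\tilde P=\operatorname{div}\tilde S .
\]
Near the origin, $\tilde S$ is the sum of a field bounded by $|S|+|S|^\circ$, and of a field supported in $\An_{|t|^{1-\kappa}}$ whose $L^2$ norm is $\ls\|\dd\|+\|S\|$, taken on that annulus. By Lemma \ref{lem_loc}, $\av{|x|^{1-\kappa}\tilde S}_{B_r}\ls r^{2-5\kappa}$. Hence $\omega\tilde S\in L^2_{t,x}$, where
\[
\omega=|x|^{1-\kappa}(|x|^2+|t|)^{-3/2+3\kappa}.
\]
The weight $\omega^2$ belongs to the parabolic class $A_2$, because $|x|^{2-2\kappa}\in A_2(\mathbb R^2)$ and its homogeneity $-4+10\kappa$ lies in $(-4,4)$. The singular integral $\nabla(\partial_t-\gamma\Delta)^{-1}\operatorname{div}$ is bounded on $L^2$ for such weights (see e.g.\ \cite{DK}). Therefore $\av{|x|\nabla\tilde P}_{B_r}\ls r^{2-6\kappa}$. The same bound holds for $\av{\tilde P}_{B_r}$, by Poincar\'e's inequality on circles.

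Testing the equation with $\eta^2|x|^2\tilde P$, where $\eta$ is a cut-off for $Q_r$, gives $\|x\tilde P(t)\|_{B_r}\ls r^{3-6\kappa}$. On $B_{2r^{2-2\kappa}}$ we use \eqref{cac} instead. Since $\kappa$ is arbitrary, the lemma follows.
\end{proof}

\section{Following a bubble}\label{sec_track}

Let $\Gamma_s(x)=\exp(-|x|^2/4\gamma s)$, cut off at a fixed distance from $0$. For $s\ls r^2$, this factor makes the region $|x|\ge r^{1-\kappa}$ negligible. For $|x|\le r^{1-\kappa}$, the estimates stated on $Q_r$ hold with a loss $r^{-C\kappa}$. We use this without comment in error terms which gain a power of $r$. From now on $R=r^{3/2}$.

Let $\ve_1>0$ be a small constant, fixed below in terms of the energy, and take $r_0$ small accordingly. For $k=1,2,3$, a pair $(y,\lambda)$ with $|y|,\lambda\le r_0$ is \emph{$k$-admissible} at time $t$ if
\[
\osc(B_\lambda(y))\ge\ve_1/k,\qquad\Big(\fint_{B_\vr(y)}|u-e|^2\Big)^{1/2}\le k/20\quad\text{for }\lambda\le\vr\le r_0 .
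\]
By Lemma \ref{lem_loc}, this forces $|y|+\lambda\lp r^2$ when $|t|\le r^2$. We define
\[
\mathcal K=(1-\chi_\lambda)\Gamma_{|t|}/\bar x,\qquad Z(t,y,\lambda)=\int\mathcal K(x-y)\Phi(t,x)\,dx .
\]

\begin{proposition}\label{pro_track}
At time $t_0=-r^2$, the set $\Sigma$ is not empty and there is a $1$-admissible pair. For every $2$-admissible pair,
\[
Z(t_0,y,\lambda)=-4\pi\gamma\int_{t_0}^0\hat a\,dt+o\big(r^2X(4r)\big).
\]
\end{proposition}

We need two estimates at a fixed time. First, if $O$ is a disc or a dyadic annulus of radius $\vr$, Poincar\'e's inequality for $|\xi|$ and the energy bound give
\begin{equation}\label{coer}
\vr^{-1}\|\nabla u\|_{L^1(O)}\fint_O|\xi|\ls\|\nabla\xi\|_O+\big\||\nabla u|\xi\big\|_O .
\end{equation}
Note that $\osc(O)\ls\vr^{-1}\|\nabla u\|_{L^1(O)}$. The second estimate is a summability property of the necks.

\begin{lemma}\label{lem_neck}
Let $t\in[-r^2,0)$ and $|y|\le R$. Let $\vr_j=2^{-j}R$ and $O_j=\{\vr_j/2\le|x-y|\le2\vr_j\}$. Then, for every $J$,
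\begin{gather*}
\sum_{j\le J}\osc(O_j)\ls\max_{j\le J}\osc(O_j)+o(1),\\
\int_{B_R(y)}\frac{|\nabla u|}{|x-y|}\ls1,\qquad\int_{B_R(y)}\frac{|\nabla u||\psi_a|}{|x-y|}\ls\|\dd_a\|_{B_{3R}}+r^cN .
\end{gather*}
\end{lemma}

\begin{proof}
Put $\beta_j=\osc(O_j)$ and $\ell_j=\vr_j^{-1}\|\nabla u\|_{L^1(O_j)}$, so that $\beta_j\ls\ell_j\ls1$. Fix $K$ large. For all but a bounded number of indices $j$, the energy on $\bigcup_{|i-j|\le K+2}O_i$ is as small as we wish. For these indices, \eqref{wente}, \eqref{mor} and Morrey's lemma show that $u$ maps $\bigcup_{|i-j|\le K}O_i$ into a small cap. In a coordinate centred there, $u$ is the sum of a holomorphic function and of a Cauchy transform whose gradient is $O(\vr_j^c)$ in $L^2$. The Laurent series gives
\[
\ell_j\le C2^{-K}(\beta_{j-K}+\beta_{j+K})+C_K\vr_j^c .
\]
So both $\beta$ and $\ell$ satisfy $f_j\le\frac14(f_{j-K}+f_{j+K})+C\vr_j^c$. Summing proves the first two claims.

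Let $q_j=\fint_{O_j}|\psi_a|$ and $\mathcal D=\|\dd_a\|_{B_{3R}}$. Then $|q_{j+1}-q_j|\ls\mathcal D$ and $q_0\lp N$. By \eqref{coer}, $q_j\ell_j\ls\mathcal D$ for all $j$. We multiply the inequality for $\ell_j$ by $q_j$ and sum, which gives $\sum q_j\ell_j\ls\mathcal D+r^cN$. Replacing $|\psi_a|$ by $q_j$ on $O_j$ costs $\sum\|\nabla\psi_a\|_{O_j}\|\nabla u\|_{O_j}\ls\mathcal D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_track}]
\textit{Step 1: admissible pairs.} If $\Sigma$ does not meet a disc $B_{K\vr}(y)$, the decomposition of $w$ used above gives $\|\nabla u\|_{B_\vr(y)}\ls K^{-1}+o(1)$. This has two consequences. First, $\Sigma(t_0)\ne\emptyset$, since otherwise \eqref{loc} would prevent concentration. Second, if $(y,\lambda)$ is $3$-admissible, then $\Sigma$ has a point within distance $C\lambda$ of $y$.

Every $y\in\Sigma(t)$ is the centre of a $1$-admissible pair. Indeed, let $\lambda_0\le r_0$ be the largest radius at which the quadratic mean of $|u-e|$ equals $1/20$, and let $\vr_J\in[\lambda_0,2\lambda_0)$. Telescoping the means over the $O_j$ and using Lemma \ref{lem_neck}, we get
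\[
1\ls o(1)+\max_{j\le J}\osc(B_{2\vr_j}(y)).
\]
This determines $\ve_1$.

\textit{Step 2: evolution for a fixed $3$-admissible pair.} Let $s=|t|$ and $P_a=\chi(w)\psi_a^w$. The second identity in \eqref{Phi} holds with $P_a$ in place of $P$, and with a term $S_a$ satisfying
\[
|S_a|\ls|u-e||\nabla u||\psi_a|+|a||\psi|+|x||\nabla u|+|x|+|u-e| .
\]
Moreover $P_a=\db\Phi+\hat a+O(1_\Sigma|\nabla u|+|a||u-e|)$, and
\[
\partial_t\mathcal K=s^{-1}(1-\chi_\lambda)\db\Gamma_s,\qquad-4\gamma\partial\mathcal K=s^{-1}(1-\chi_\lambda)\Gamma_s+O(\lambda^{-2}1_{B_{2\lambda}}).
\]
In $\partial_tZ$ the terms containing $\Phi$ add up to $s^{-1}\int(1-\chi_\lambda)\db(\Gamma_s\Phi)=O(\lambda/s)$. The term $F_0$ cancels by symmetry, and $\int\Gamma_s=4\pi\gamma s$. Thus
\[
|\partial_tZ-4\pi\gamma\hat a|\ls\frac{\lambda+|\Sigma|^{1/2}}s+\fint_{B_{2\lambda}(y)}|\psi_a|+\int|\mathcal K|\big(|S_a|+1_\Sigma|u_t|\big)+r^{3/2}.
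\]
The second term is $\ls\|\dd_a\|_{B_R}$ by \eqref{coer}. By admissibility, $|\Sigma\cap O_j|\ls\vr_j^2\|\nabla u\|_{O_j}^2$ when $\vr_j\ge\lambda$, so $\|1_\Sigma\mathcal K\|\ls1$. The first term of $S_a$ is bounded by Lemma \ref{lem_neck} on $B_R(y)$, and contributes $\lp r^{1/2}N$ outside. The other terms of $S_a$ contribute $\lp r^2(1+N)$. Finally, $u(0)$ is close to $e$, so that
\begin{equation}\label{size}
\lambda+|\Sigma|^{1/2}\ls\|u(t)-u(0)\|_{B_R}\le\sqrt s\,r\av{u_t}_{B_R}.
\end{equation}
By \eqref{inner}, all these errors have a majorant, independent of the pair, whose time integral is $o(r^2X(4r))$.

\textit{Step 3: change of pair.} We keep a pair $(y,\lambda)$ until $\int\|u_t\|_{B_R}dt$ has increased by $c\lambda$. Until then it remains $3$-admissible. By Step 1 we may then replace it with a $1$-admissible pair $(y',\lambda')$ such that $|y-y'|\ls\lambda$. Since $|\nabla_yZ|\ls\int|\mathcal K||\nabla u|\ls1$, the jump of $Z$ is $\ls\lambda+\lambda'$.

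There are finitely many changes before any negative time, because $u$ is smooth there. By construction and \eqref{size}, the jumps add up to $O(r^2\av{u_t}_{B_R})=o(r^2X(4r))$. As $|Z|\ls\sqrt s\to0$, the proof is complete.
\end{proof}

\begin{corollary}\label{cor_size}
In the ballistic regime, $|\Sigma(-r^2)|^{1/2}\gtrsim r^2|\mu(r)|/\log(1/r)$.
\end{corollary}

\begin{proof}
Write $\mathcal K=-\db\Lambda$, where $\Lambda$ is radial and has Gaussian decay. Then $|\Lambda|\ls\log(2+r/|x|)$ and $\int\Lambda=(4\pi\gamma+o(1))r^2$. By \eqref{Phi},
\[
Z=\int\Lambda(x-y)P\,dx+O\big(|\Sigma|^{1/2}\log(1/|\Sigma|)\big).
\]
The functions $P(r^2t,rx)/\mu(r)$ tend to $1$ in $L^2_{loc}$. They are locally bounded in $L^\infty_tL^2_x$, with polynomial growth in $x$, and by \eqref{P} they are equicontinuous in time with values in $H^{-2}_{loc}$. So they converge weakly at $t=-1$, and the integral equals $(4\pi\gamma+o(1))r^2\mu(r)$. On the other hand $Z=o(r^2|\mu(r)|)$ by Proposition \ref{pro_track}.
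\end{proof}

\section{The angular momentum}\label{sec_mom}

Let $\Omega u=\partial_\theta u+e\times u$, so that $(\Omega u)^w=\partial_\theta v/x$. The only non-constant holomorphic maps with $\Omega u=0$ are the bubbles $w=z/x$.

\begin{proposition}\label{pro_mom}
For $t\in[-r^2,0)$ and $\vr\le r$, one has $\|\Omega u(t)\|_{B_\vr}\lp r^3+\vr^2$.
\end{proposition}

\begin{proof}
Fix a small $\kappa$, and let $\vr_1=r^{2-\kappa}$, $\vr_2=r^{2-2\kappa}$ and $Y=r^3+\sup_t\|\Omega u\|_{B_{2\vr_1}}$.

\textit{Step 1: the exterior region.} Outside $B_{\vr_1}$ we have $\db v^\perp=xP^\perp$. At $t=0$, $|v|\lp r^2$ on $\An_r$, and $\|xP^\perp\|_{\An_r}\lp r^3$. We integrate this equation for each Fourier mode $e^{ik\theta}$, starting from $0$ if $k\le2$ and from a fixed radius if $k\ge3$. This gives a constant $a_*$ such that $\tilde v=v^\perp-a_*x^2$ satisfies
\begin{equation}\label{outer}
\|\tilde v(t)\|_{\An_r}\lp r^4
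\end{equation}
at $t=0$. By \eqref{Phi} and Lemma \ref{lem_perp}, $\av{v_t^\perp}_{\An_r}\lp r^2$. So \eqref{outer} holds on $[-r^2,0]$.

The Beurling transform maps $L^2(\An_{\vr'})$ to $L^2(\An_\vr)$ with norm $\ls\min(\vr/\vr',\vr'/\vr)$. We apply it to $\db\big((\chi_r-\chi_{\vr_1})\tilde v\big)$ and use Lemma \ref{lem_perp}. For $2\vr_1\le\vr\le r/2$,
\begin{equation}\label{ext}
\|\nabla\tilde v(t)\|_{\An_\vr}\lp\frac{\vr_1}\vr Y+r^3,\qquad\av{\nabla\tilde v}_{\An_\vr}\lp\frac{\vr_1}\vr Y+\vr r^2 .
\end{equation}
Since $(\Omega u)^w=\partial_\theta\tilde v/x+2ia_*x$, it remains to prove that $Y\lp r^{3-2\kappa}$.

\textit{Step 2: the functional.} Let $M=1-u_3$. The area form of $\mathbb S^2$ is $d(M\,d\arg w)$. For $\vr\ge\vr_1$ set
\[
V(\vr)=\int_{B_\vr}(|x|^2\mathcal J-2M)\,dx-\vr^2\oint_{\partial B_\vr}M\,d\arg w .
\]
The line integral differs from $\int_{B_\vr}\mathcal J$ by a multiple of $4\pi$. Differentiating with respect to $u$ and to $\vr$, we find
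\begin{equation}\label{dV}
\delta V=2\int_{B_\vr}\delta u\cdot i\,\Omega u,\qquad V'(\vr)=-4\vr\oint\frac{\operatorname{Im}(\bar v\,dv)}{\vr^2+|v|^2}.
\end{equation}
Let $l$ be the length of the curve $v(\partial B_\vr)$. The exterior derivative of the last form is $O(\vr^{-2})$, so the isoperimetric inequality gives
\begin{equation}\label{iso}
|V'(\vr)|\ls l^2/\vr\ls\int_{\partial B_\vr}|\Omega u|^2 .
\end{equation}

\textit{Step 3: coercivity.} Let $V_s$ be the value of $V$ for the map $w_s(x)=e^sw(e^sx)$ and the radius $e^{-s}\vr$. This deformation does not change the boundary curve of $v$. At $s=0$ its generator is $\partial v+\bar x\vp$, while $(i\,\Omega u)^w=-\partial v+\bar x\vp$. So \eqref{dV} gives
\[
\frac{dV_s}{ds}=-8\int_{B_\vr}\frac{|\partial v|^2-|x\vp|^2}{(1+e^{2s}|w|^2)^2}+O(l^2).
\]
Since $\mathcal J\ge-|\psi|^2$ for any map, we also have $V_s\ge-\|x\psi\|^2_{B_\vr}-Cl^2-Ce^{-2s}$. We integrate up to $s=3\log(1/r)$, and keep the term $|\partial v|^2$ only for $s\le1$. This yields
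\begin{equation}\label{bog}
c\|\Omega u\|^2_{B_\vr}\le V(\vr)+C\log(1/r)\big(\|x\psi\|^2_{B_\vr}+l^2\big)+Cr^6 .
\end{equation}

\textit{Step 4: almost conservation.} Let $\mathcal V(t)=-\int V(\vr)\,d\chi_R(\vr)$. For fixed $\vr>0$ and $t$ close to $0$, $V(\vr)$ is defined and is $O(\vr^2)$. Letting $\vr\to0$ and using \eqref{iso}, we get $|\mathcal V(0^-)|\ls\|\Omega u(0)\|_{B_{2R}}^2\lp r^6$. By \eqref{dV} and \eqref{eq},
\[
\mathcal V'=-8\int\gamma\psi\cdot i\bar D(\chi_R\Omega u)+O\big(\|F\|_{B_{2R}}\|\Omega u\|_{B_{2R}}\big).
\]
The last term is $\lp rY$, by \eqref{ext}. One has
\[
(\bar D\Omega u)^w=\partial_\theta\vp-\frac{2\bar w\vp}{1+|w|^2}(\Omega u)^w,\qquad|\bar D\Omega u|\ls|\psi|+|x|\dd .
\]
So the disc $B_{\vr_1}$ contributes $\lp\vr_1^2N^2$. Outside this disc, $|w|+|\Omega u|\lp r^2/|x|$. Up to an error $\lp r^4N^2+rYN$, the integral is therefore a linear combination of the real and imaginary parts of
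\[
\int_{|x|>\vr_1}\chi_RP\,\overline{\partial_\theta P},\qquad\int P\,\overline{\db\chi_R\,\partial_\theta\tilde v/x},\qquad\int P\,\bar x\,\partial\chi_R .
\]
In the first two integrals $P$ can be replaced with $P^\perp$. By Lemma \ref{lem_perp} and \eqref{ext}, their time integrals are $\lp r^6+r^{3-\kappa}Y$. By \eqref{Phi}, the third one equals
\[
-\frac1{4\gamma}\frac d{dt}\int\chi_R\bar x\Phi+O\Big(\int_{B_{2R}}|x|\big(|S|+1_\Sigma|u_t|\big)\Big).
\]
The error is $\lp r^4(1+N)$. Also $2i\int\chi_R\bar x\Phi=\int\chi_R\bar x(\partial_\theta+i)\Phi$, which is $\lp R^2Y$. Altogether,
\[
|\mathcal V(t)|\lp r^{6-2\kappa}+r^{3-\kappa}Y .
\]

\textit{Step 5: conclusion.} We average \eqref{bog} over $\vr\in[\vr_2,2\vr_2]$, and compare $V(\vr)$ with $\mathcal V$ by \eqref{iso} and \eqref{ext}. With \eqref{cac}, this gives
\[
Y^2\lp r^{6-4\kappa}+r^{3-\kappa}Y+r^{2\kappa}Y^2 ,
\]
and the claim follows.
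\end{proof}

\section{Identification of the reduced equation}\label{sec_red}

In this section the regime is ballistic. At scale $r$ we only consider times in $[-r^2,-r^2/4]$, and $\av{\cdot}$ is restricted to this interval. Fix a smooth radial probability density $k$ supported in $\An_1$, and set
\[
z(t)=\int v\big(t,|t|^{0.99}x\big)k(x)\,dx,\qquad g=(1+|z|^2/|x|^2)^{-2}.
\]

\begin{lemma}\label{lem_shape}
Fix $\kappa>0$. For $r^{5/2-\kappa}\le|x|=\vr\le r$,
\begin{gather}
\delta_1:=r^{-2}\vr|\nabla v|\lp\frac{r^5}{\vr^2}+\frac\vr r,\qquad\delta_2:=\delta_1+r^{-2}|v-z|\lp\frac{r^5}{\vr^2}+\frac\vr r+r^{0.98},\label{dev}\\
|v^\circ-z|+\|\nabla v^\circ\|_{\An_\vr}\lp(r^{3.9}+\vr^2)N .\label{rad}
\end{gather}
Moreover $r^2|\mu(r)|/\log(1/r)\ls|z|\lp r^2$, and the quadratic mean of $\dot z$ is $o(|\mu(r)|)$.
\end{lemma}

\begin{proof}
We have $|\nabla u|\ls(1+|\Omega u|)/|x|+|\psi|$. By Proposition \ref{pro_mom}, \eqref{eps} applies on discs of radius $c|x|$ in our region. Interpolating with the $L^2$ bounds on $\Omega u$ and $\psi$, we get
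\[
|\nabla v|\lp(r^3/\vr+r)(1+|v|^2/\vr^2).
\]
For $\vr\ge r^{1.98}$, Lemma \ref{lem_loc} gives $|v|\lp r^2$. This bound propagates inward by continuity, and \eqref{dev} follows. Since $\partial_\vr v^\circ=2\vr\vp^\circ$, \eqref{N} gives \eqref{rad}.

By \eqref{dev}, $|\Sigma|^{1/2}\ls|z|+r^{9/4}$, so Corollary \ref{cor_size} bounds $|z|$ from below. Finally, differentiating the definition of $z$ gives $|\dot z|\ls\|u_t\|_{B_R}+r^{0.9}$, and we use \eqref{inner}.
\end{proof}

Other bubbles may be present near the origin, where Lemma \ref{lem_shape} does not apply. With \eqref{dev} alone, their effect on $z$ could be as large as that of the noise. The next lemma gains a power, by showing that they dissipate little.

\begin{lemma}\label{lem_quiet}
There is $c_1\in(0,1/10)$ such that
\[
\av{\psi}_{\An_\vr}\ls r^{c_1}\vr\ \text{ for }r^{5/2}\le\vr\le r^{9/4},\qquad\av{\sqrt g\,\vp^\perp}_{\An_\vr}\ls r^{c_1}\vr\ \text{ for }r^{9/4}\le\vr\le r .
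\]
\end{lemma}

\begin{proof}
For $\vr\ge r^{7/4}/2$ this follows from Lemma \ref{lem_perp}. On $r^{9/4}\le|x|\le2r^{7/4}$ we have $\delta_2\lp r^{1/2}$. There the metric is $4g(1+O(r^{1/3}))$, and $B=B_0+O(r^{1/3}/|x|)$ with $B_0=\partial\log g$. The operator $x(\partial+B_0)$ commutes with circular means.

For $r^{9/4}\le\vr\le r^{17/8}$ and $\eta=\chi_{r^{7/4}}$, define the tangent fields
\[
\xi=\eta\big(\psi-(1-\chi_\vr)\vp^\circ\partial_w\big),\qquad\vartheta=\eta\big(u_t-(1-\chi_\vr)x^{-1}v_t^\circ\,\partial_w\big).
\]
Taking circular means in \eqref{eq} (multiplied by $x$) and in $\vp_t=\db w_t$, we get $\nabla_t\xi=\bar D\vartheta+\mathcal E_1$ and $\vartheta=4\gamma D\xi+\mathcal E_2$. Hence
\[
\frac d{dt}\|\xi\|^2+4\alpha\|D\xi\|^2\ls\|\mathcal E_2\|^2+\Big|\int\xi\cdot\mathcal E_1\Big| .
\]
The errors are of four kinds.

(i) The terms $F$ and $B-B_0$ contribute $O(r^c(1+N))$ to $\|\mathcal E_2\|$.

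(ii) The Christoffel terms in $\mathcal E_1$ contribute $\lp r^{-1/4}\|u_t\|_{B_r}\|\psi\|^2_{L^4(B_r)}\lp r^{3/4}N^2$.

(iii) Derivatives of $\eta$ multiply only $\vp^\perp$ and $v_t^\perp$. Their contribution has time average $O(r^c)$, by Lemma \ref{lem_perp}.

(iv) Derivatives of $\chi_\vr$ give $\partial\chi_\vr\,\vp^\circ$ in $\mathcal E_2$, and the radial function $x^{-1}\db\chi_\vr\,v_t^\circ$ in $\mathcal E_1$. Up to $O(r^cN^2)$, the latter pairs only with $\vp^\circ$. Now
\[
(\nabla_\theta\psi)^w=\partial_\theta\vp+\Big(\frac{2i|z|^2}{|x|^2+|z|^2}+O(r^{1/3})\Big)\vp ,
\]
and $|x|\le|z|$ on $\An_\vr$. The circular mean of this identity gives $\vr^{-1}\|\sqrt g\vp^\circ\|_{\An_\vr}\ls\|\dd\|_{\An_\vr}+r^cN$. So these terms contribute $\ls\|\dd\|^2_{\An_\vr}+r^cN^2$.

By \eqref{mor}, $\|\xi\|^2\ls r^{2+c}$ at all times. We integrate in time and use \eqref{wei} and \eqref{N}, which gives
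\[
\av{\dd}^2_{B_\vr}+\av{\nabla\xi}^2+\av{|\nabla u|\xi}^2\ls\av{\dd}^2_{\An_\vr}+r^c .
\]
Filling the hole, we obtain $\av{\dd}^2_{B_\vr}\le(1-c)\av{\dd}^2_{B_{2\vr}}+Cr^c$. There are $\simeq\log(1/r)$ dyadic values of $\vr$, so $\av{\dd}_{B_{4r^{9/4}}}\ls r^c$ with a smaller $c$.

For $\vr=2r^{9/4}$ we conclude that $\av{\nabla\xi}+\av{|\nabla u|\xi}\ls r^c$. Then \eqref{coer} bounds the mean of $|\xi|$ on $B_{2|z|}$. Poincar\'e's inequality transfers this bound to the other radii, with a logarithmic loss.
\end{proof}

Fix $\kappa=c_1/10$. For $t_1>t$ we define
\[
\mathcal Z(t,t_1)=\int\mathcal K_1w\,dx,\qquad\mathcal K_1=(1-\chi_{|t|^{5/4-\kappa}})\,g\,\Gamma_{t_1-t}/\bar x .
\]
We also have $\int g\Gamma_s|x|^{-2}dx=f(|z|^2/s)$, up to a negligible term, where
\begin{equation}\label{f}
f(\zeta)=\pi\int_0^\infty\frac{p\,e^{-\zeta p/4\gamma}}{(1+p)^2}\,dp=-\pi\log\zeta+\mathrm{const}+f_*(\zeta).
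\end{equation}
For small $\zeta$ and $k\le2$, $|(\zeta\partial_\zeta)^kf_*|\ls\zeta|\log\zeta|$.

\begin{proposition}\label{pro_red}
Let $t_0=-r^2\le t<0$ and $\frac14|t|^{8/5}\le t_1-t\le4|t|$. Write $f$ for the function $t'\mapsto f\big(|z(t')|^2/(t_1-t')\big)$. Then
\begin{equation}\label{red}
\mathcal Z(t,t_1)-\mathcal Z(t_0,t_1)=\int_{t_0}^tz\,df+4\pi\gamma\int_{t_0}^t\hat a\,dt'+O(r^{3+c}).
\end{equation}
If $|t|\simeq r^2$, one also has $|\mathcal Z(t,t_1)|\lp r^2$ and $|\mathcal Z(t,t_1)-zf|\lp(t_1-t)(1+N)$.
\end{proposition}

\begin{proof}
The function $\mathcal Z$ depends on $w$ only through $v^\circ$ and $z$, so the last assertions follow from Lemma \ref{lem_shape}. It is enough to prove \eqref{red} for $t\le-r^2/4$, and then to sum over dyadic intervals. Let $s=t_1-t$, so that $s\gtrsim r^{3.2}$. We insert in $\partial_t\mathcal Z$ the equation
\[
w_t=4\gamma g^{-1}\partial\big(g(\vp+\Xi_a^w)\big)+4\gamma(B-B_0)(\vp+\Xi_a^w)+\gamma F'^{\,w}.
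\]

\textit{Step 1: the inner cut-off.} Where the cut-off varies, $\sqrt g\lp r^{1-4\kappa}$. By Lemma \ref{lem_quiet}, the term in which its derivative meets $\vp+\Xi_a^w$ has time average $\lp r^{1-4\kappa+c_1}$. The terms in which a derivative of the cut-off meets $w$ are $\lp r^{4-8\kappa}/s$. All these are acceptable, and we omit the cut-off below.

\textit{Step 2: the main terms.} After integration by parts, as in Section \ref{sec_track}, they are
\[
\int\frac{\Gamma_sw}{\bar x}\,\partial_tg-\frac1s\int\Gamma_sw\,\db g+\frac1s\int\Gamma_sg\,\Xi_a^w .
\]
The last one is $4\pi\gamma\hat a$, up to an error $\lp|a|r^2/\sqrt s\lp r^{1.4}$. The first two involve only $v^\circ$. If $v^\circ$ is replaced with $z$, their sum is exactly $z\,df/dt$. By \eqref{rad}, the replacement costs $\lp r^{1.9}|\dot z|N+r^{3.9}N/s$, whose time integral is $\lp r^{3.3}$.

\textit{Step 3: the term $(B-B_0)\vp$.} We have
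\[
\mathcal B:=x(B-B_0)=\frac{2|v|^2-2\bar v\,x\partial v}{\vr^2+|v|^2}-\frac{2|z|^2}{\vr^2+|z|^2}.
\]
We must bound $\int\Gamma_sg\,\mathcal B\vp\,|x|^{-2}dx$, that is, the mean of $g|(\mathcal B\vp)^\circ|$ on each of $O(\log(1/r))$ annuli $\An_\vr$. Let $h=\min(1,r^2/\vr)$, and let $\delta_1$ now stand for its upper bound in \eqref{dev}. Then $\sqrt g\,h\delta_1\lp r$. In the Taylor expansion of $\mathcal B$ around $(v^\circ,x\partial v^\circ)$, the linear term has zero circular mean. Therefore
\[
|\mathcal B^\perp|\lp h^2\delta_1,\qquad|\mathcal B^\circ|\lp h^2\delta_1^2+h^2r^{-2}\big(|v^\circ-z|+\vr|\nabla v^\circ|\big).
\]
By \eqref{rad}, the last term contributes $\lp r^{1.9}N^2$.

If $\vr\le r^{9/4}$, the other terms contribute $\lp r\fint|\psi|$. If $\vr\ge r^{9/4}$, they contribute $\lp r\fint\sqrt g|\vp^\perp|+r^{3/2}N$, because $h\delta_1\lp r^{1/2}$ there. In both cases the time average is $\lp r^{1+c_1}$, by Lemma \ref{lem_quiet}.

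\textit{Step 4: the remaining terms.} The term $(B-B_0)\Xi_a^w$ contributes $\lp|a|\sup\sqrt g\,h^2\delta_2\lp r^{1.9}$. In $F'$, the value of the Lipschitz part at $(t,0,e)$ cancels by symmetry. The rest contributes $\lp r^2(1+N)$, by Lemma \ref{lem_loc}.
\end{proof}

\section{Proof of the main result}\label{sec_end}

\begin{proof}[Proof of Lemma \ref{lem_quant}]
The concentrated masses are the same for $m$ and $U$. Let $e_\pm$ be the densities of $E_\pm(U)$. Integration by parts gives
\[
\Big|\frac d{dt}\int\eta\,e_\pm\Big|\ls1+\|U_t\|^2+\|\nabla\eta\|_\infty\|U_t\|\qquad(0\le\eta\le1).
\]
So $e_\pm dx$ converge as $t\uparrow T$. For every $K>0$, the atom at $x_0$ is the limit of $\int\chi_{K\sqrt{T-t}}(x-x_0)e_\pm dx$.

Choose $t_n\uparrow T$ with $(T-t_n)\|U_t(t_n)\|^2\to0$, and rescale $U(t_n)$ by $\sqrt{T-t_n}$. The tension fields tend to zero in $L^2$, and the weak limit is constant. By the energy identity \cite{Q,DT}, a subsequence decomposes into finitely many harmonic spheres, with no energy left in the necks. Each of them is holomorphic or antiholomorphic, with energy in $4\pi\mathbb N$.
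\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_noise}]
The bound $n(r)\lp r$ follows from the H\"older regularity of $A$. Fix $(T,x_0)$. Let $\xi_j$ be $2^{j/3}$ times the $C^{1/3}$ seminorm of $A(\cdot,x_0)$ on $[T-4^{-j},T-4^{-j-1}]$. Since $A(\cdot,x_0)$ is an It\^o process with bounded coefficients, $\mathbb E[e^{\xi_j}|\mathcal F_{T-4^{-j}}]\le C$. Hence $\mathbb P(\sum_{j\le10n}\xi_j>C'n)\le2^{-100n}$ for some $C'$.

By the Borel--Cantelli lemma, the opposite inequality holds for large $n$ at all points $(T,x_0)$ of a grid of mesh $2^{-20n}$ in a bounded set. Now $2^jn(2^{-j})\le1+\sum_{i\ge j}2^{(j-i)/3}\xi_i$. For $j\le n$, the terms $i>10n$ and the passage to the nearest grid point cost $O(1)$, because $A\in C_t^{0.49}C_x^1$.
\end{proof}

Suppose that pure singular points occur with positive probability. Restricting to a smaller event, we may assume the following: $k_-=0$; the regime is fixed; $x_0$ is the only singular point in a fixed small disc; $e$ lies in a fixed small cap. We choose the coordinate $w$ smoothly in $e$.

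The estimates of Sections \ref{sec_en} to \ref{sec_red} assert that countably many Borel functions of the path $A$ are finite, and that countably many sequences of such functions tend to zero. By Egorov's theorem, there is a set $\mathcal S$ of paths, of positive probability, on which they hold with the same constants, exponents and rates. We may take $T$, $1/T$ and the norms of $A$ bounded on $\mathcal S$, and shrink the disc and the cap further. Let $\bar X=X$ in the diffusive regime, and $\bar X=n$ in the ballistic one.

We return to the original time variable. Given $t_0$, let $q(t)$ be the value of $\hat p$ for $p=A(t,x_0)-A(t_0,x_0)$. Thus $\hat a=q-q(T)$.

\begin{proposition}\label{pro_rigid}
Let $A,\tilde A\in\mathcal S$ coincide up to the time $t_0=T-\tau$, with $\tau=r^2$. Assume that $|T-\tilde T|\le\tau^{8/5}$, and that $\bar X(8r)\le Kr$ for both paths. Then, uniformly as $\tau\to0$,
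\[
\int_{t_0}^{\tilde T}\tilde q\,dt-\int_{t_0}^Tq\,dt=o(K\tau^{3/2}).
\]
\end{proposition}

\begin{proof}
We write $[Y]=\tilde Y-Y$ for any quantity $Y$.

\textit{Step 1: comparison at time $t_0$.} The two solutions have the same $U(t_0)$. Since $\Sigma\ne\emptyset$, Lemma \ref{lem_loc} shows that $x_*=[x_0]$ satisfies $|x_*|\lp r^2$. Also $|[b]|\lp r$. By \eqref{outer}, the mean of $u$ on $\An_r$ is within $\lp r^2$ of $e$, so $|[e]|\lp r^2$.

Therefore, for $|x|\lp r$, $\tilde w(x)$ is obtained from $w(x+x_*)$ by a rotation whose vector is $c_*+[b]\cdot x$, up to an error $\lp r^3$. Here $c_*$ is constant and $|c_*|\lp r^2$. At the point $e$, this rotation adds to the coordinate a constant, a multiple of $x$, and $\widehat{[b]}\,\bar x$. Only the last term has non-zero integral against our kernels. Finally, $\widehat{[b]}$ is within $\lp r^2$ of $[q(T)]$.

\textit{Step 2: the diffusive regime.} Let $(y,\lambda)$ be $1$-admissible for $u$ at time $t_0$. Then $(y-x_*,\lambda)$ is $2$-admissible for $\tilde u$. Since $\int|\mathcal K||u-e|\lp r^2$, Step 1 gives
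\[
[Z]=4\pi\gamma\tau[q(T)]+O(r^{3+c}).
\]
We subtract the identities of Proposition \ref{pro_track} for the two paths. The terms $[q(T)]$ cancel, and the claim follows.

\textit{Step 3: the ballistic regime; equation for the difference.} By \eqref{dev} and Step 1, $\tilde z=zx/(x+x_*)+O(r^{2.9})$ on the circle $|x|=r^{1.99}$. Hence $|x_*|\le r^{2.8}$.

The translation by $x_*$ does not change the residue of $z/x$. It changes $w-z/x$ by $O(|x_*|r^2\delta_2/|x|^2)$, whose integral against $|\mathcal K_1|$ is $\lp r^{3.7}$. Also $\int|\mathcal K_1|(|w|+|w|^2)\lp r^2$. Setting $d=[z]$, we obtain $d(t_0)=O(r^{3.5})$ and
\[
[\mathcal Z(t_0,t_1)]=4\pi\gamma(t_1-t_0)[q(T)]+O(r^{3+c}).
\]

Let $\tau_i=2^{-i}\tau$ and $I_i=[T-\tau_i,T-\tau_{i+1}]$ for $0\le i<\bar n$, where $\tau_{\bar n}\simeq\tau^{1.55}$. Put $t_*=T-\tau_{\bar n}$ and $L=\log(1/\tau)$. Let $d_i$ be the quadratic mean of $d$ on $I_i$, and $\bar d=\max_i2^{ci}d_i$, with $c\le1/100$ small. Define
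\[
\Theta(t,t')=\int_t^{t'}\frac z{|z|}\,d|z| .
\]
We have $\big|[z/|z|]\big|\le2|d|/\max(|z|,|\tilde z|)$. One integration by parts therefore gives
\[
|[\Theta(t,t')]|\ls|d(t)|+|d(t')|+\int_t^{t'}|d|\Big(\frac{|\dot z|}{|z|}+\frac{|\dot{\tilde z}|}{|\tilde z|}\Big).
\]
By Lemma \ref{lem_shape}, the part of this integral over $I_k$ is $o(L)d_k$.

We subtract the two identities \eqref{red} and use \eqref{f}. Taking $(t,t_1)=(t_*,T)$, we get
\begin{equation}\label{one}
\pi\int_{t_0}^{t_*}\frac{d(t')\,dt'}{T-t'}+2\pi[\Theta(t_0,t_*)]=4\pi\gamma\int_{t_0}^{t_*}[q]+\mathrm{err}.
\end{equation}
Taking $t\in I_i$ and $t_1=t+s_i$, with $s_i=\tau_i^{8/5}$, we get
\begin{equation}\label{two}
[zf](t)+\pi\int_{t_0}^t\frac{d(t')\,dt'}{t+s_i-t'}+2\pi[\Theta(t_0,t)]=4\pi\gamma\int_{t_0}^t[q]+\mathrm{err}.
\end{equation}
Here $\mathrm{err}=O(\tau^{3/2+c}+\tau^c\bar d)$ in quadratic mean on $I_i$. It contains $[\int z\,df_*]$, which is treated like $[\Theta]$ and carries the factor $|z|^2/(t_1-t')\lp\tau^{2/5}$.

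\textit{Step 4: estimate of the difference.} On $I_i$, both $|z|$ and $|\tilde z|$ are $\tau_i^{1+o(1)}$. Hence
\[
[zf]=\big(\tfrac25\pi\log(1/\tau_i)+o(L)\big)d .
\]
We subtract \eqref{one} from \eqref{two}, multiply by $\overline{d(t)}$, integrate over $I_i$, and take the real part. The memory term of \eqref{two} is split according to the interval $I_k$ containing $t'$.

For $k=i$ its contribution is non-negative, because the kernel $1/(s_i+|t-t'|)$ is positive definite. For $k=i-1$ its quadratic mean is $O(d_{i-1})$, by Hilbert's inequality. For $k\le i-2$ its kernel differs from that of \eqref{one} by $O(\tau_i/\tau_k^2)$. Since $|q|+|\tilde q|\ls Kr$, we obtain
\[
Ld_i\ls2^{-i}K\tau^{3/2}+o(L)\Big(\sum_{k\ge i}d_k+\sum_{k<i}2^{k-i}d_k\Big)+\tau^{3/2+c}+\tau^c\bar d .
\]
Multiplying by $2^{ci}\ls\tau^{-0.55c}$, we conclude that $\bar d\ls K\tau^{3/2}/L$. The left side of \eqref{one} is then $o(K\tau^{3/2})$. The integrals of $q$ and $\tilde q$ after $t_*$ are negligible, so the proof is complete.
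\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm}]
Fix a large integer $p$, and let $\delta=4^{-p}$. For large $n$, cover the range of $T$ with $O(\delta^{-8n/5})$ intervals $[\hat T,\hat T+\delta^{8n/5}]$, and put $t_k=\hat T-\delta^k$. Call $k$ \emph{good} if $\bar X(2^{4-pk})\le p^22^{-pk}$. By the Ces\`aro bound, at most $Cn/p$ indices $k<n$ are not good. So, for any fixed $k_0$ and for $n$ large, at least $0.9n$ indices in $[k_0,n)$ are good.

Fix the interval and the set of good indices. Let $\mathcal S'\subset\mathcal S$ be a compact set of paths with these data. Let $\mathcal S_k\in\mathcal F_{t_k}$ be the event that $A$ coincides up to $t_k$ with an element of $\mathcal S'$. These events decrease with $k$ and contain $\mathcal S'$.

Let $k\ge k_0$ be good, and condition on a past belonging to $\mathcal S_k$. Choose an element of $\mathcal S'$ with this past, and use its $x_0$ and $e$ to define $q$, with $t_0=t_k$. By Proposition \ref{pro_rigid} and Step 1 of its proof, on $\mathcal S_{k+1}$ the variable
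\[
\delta^{-3k/2}\int_{t_k}^{t_{k+1}}q\,dt
\]
lies in a fixed disc of radius $Cp^2\delta$, provided $k_0$ is large. The radius accounts for the omitted integral over $[t_{k+1},T]$.

Freeze $\mathcal R$ at time $t_k$ in the equation for $A$. This shows that, conditionally, the variable is Gaussian up to an error $O(\delta^{k/2})$ in $L^2$. By \eqref{H}, the covariance of this Gaussian on $\mathbb C$ is bounded below, uniformly. Hence, if $p$ and then $k_0$ are large,
\[
\mathbb P(\mathcal S_{k+1}\,|\,\mathcal F_{t_k})\le Cp^4\delta^2+C\delta^{k-2}\le\delta^{1.9}.
\]
Multiplying over the good indices gives $\mathbb P(\mathcal S')\le\delta^{1.71n}$. By inner regularity, and summing over the intervals and the sets of good indices,
\[
\mathbb P(\mathcal S)\ls\delta^{-1.6n}\,2^n\,\delta^{1.71n}\longrightarrow0 .
\]
This contradicts $\mathbb P(\mathcal S)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
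Before $T$ the degree is constant, and $E=4\pi|\deg m_0|+2\min(E_+,E_-)$. This gives the first claim.

Let $\eta=4\pi|\deg m_0|+8\pi-E(m_0)$, and stop when $E$ has increased by $\eta/2$. On $\{T<\infty\}$ this happens before $T$. Until then, It\^o's formula gives
\[
dE\le-\alpha\|m\times\Delta m\|^2dt+C\ve^2dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C\ve^2\|m\times\Delta m\|^2dt ,
\]
where $\mathcal M$ is a local martingale. If $T\le\eta/(4C\ve^2)$, then $\mathcal M-\alpha\langle\mathcal M\rangle/(C\ve^2)$ reaches $\eta/4$. By the exponential martingale inequality, this has probability at most $\exp(-\alpha\eta/2C\ve^2)$.
\end{proof}

\end{document}
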